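\documentclass[10pt,letterpaper]{amsart}
\usepackage{amssymb,amsmath,enumitem}
\setlist[enumerate,1]{label=\textnormal{(\arabic*)}}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ep}{\varepsilon}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fJ}{\mathfrak{J}}
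\newcommand{\fL}{\mathfrak{L}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\re}{Re}

\title[Scaling Laws for Lyapunov Exponents]{Scaling Laws for Lyapunov
  Exponents at Weak Disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 37H15, 60B20; Secondary: 60H10, 82B44}
\keywords{Lyapunov exponents, random matrix products, weak disorder,
  linear stochastic differential equations, small noise, lattices}

\begin{document}
\begin{abstract}
  When an elliptic or parabolic matrix is perturbed by disorder of
  strength $\ep$, the Lyapunov exponents of the resulting random
  product merge as $\ep\to0$.  We determine how fast they merge, in
  every dimension, for any Jordan form and with no non-degeneracy
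  assumption on the disorder.  Along an analytic family, the spread of
  the exponents either vanishes identically or is asymptotic to
  $c\,\ep^s$ or $c\,\ep^s/\log(1/\ep)$, with $c>0$ and $s$ rational.
  The number $s$ is computed from second moments.  The same
  classification holds for every meromorphic family of linear
  stochastic differential equations.
\end{abstract}
\maketitle

\section{Introduction}

An old problem in the theory of random matrix products is to describe
the Lyapunov exponents when the randomness is weak.  Let $g(\ep)$ be a
random invertible $d\times d$ matrix which is analytic in $\ep$ and
deterministic at $\ep=0$.  Let $\lambda_1\ge\dots\ge\lambda_d$ be the
exponents of a product of independent copies of $g(\ep)$, and let
$\bar\lambda$ be their mean.  If the eigenvalues of $g(0)$ have equal
modulus, then $\lambda_1-\bar\lambda$ tends to zero with $\ep$.
Furstenberg's theorem \cite{Fu} shows that this difference is usually
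positive, but it does not give its size.  For the transfer matrices of
a one-dimensional random medium, that size is the inverse localization
length.  The same question arises for the Stratonovich equation
\begin{equation}\label{smallnoise}
dx=Ax\,dt+\ep\sum_i B_ix\circ dW_i,
\end{equation}
where $A$ has purely imaginary spectrum.  There, $\lambda_1$ is the
rate at which small noise destabilizes the system.

The answer is known when $g(0)$ is a rotation and the disorder is
sufficiently non-degenerate.  For $2\times2$ matrices, the exponent is
then of order $\ep^2$ \cite{PF,SB}, and Malicet \cite{Ma} compares it
with the squared distance to a group of rotations.  Planar equations
\eqref{smallnoise} are treated in \cite{AM,PaW}, and large noise in
\cite{AEW}.  In arbitrary dimension, Sadel and Schulz-Baldes
\cite{SS2} compute the coefficient of $\ep^2$.  They assume that
$g(0)$ and the mean of the first order perturbation generate compact
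groups, and that the disorder satisfies a transitivity condition.  As
they point out \cite[Remark 2]{SS2}, this excludes physical models
with parabolic channels.

Outside this setting, other rates appear.  At a band edge of the
Anderson model, $g(0)$ is a Jordan block and the exponent is of order
$\ep^{2/3}$ \cite{DG,SS1}.  Pinsky and Wihstutz \cite{PiW} obtained
fractional powers for nilpotent equations \eqref{smallnoise} by a
diagonal rescaling, again for non-degenerate noise.  Sadel and Vir\'ag
\cite{SV} use such rescalings to prove finite time diffusion limits
for Jordan blocks, and the continuum limits of $2\times2$ products are
computed in \cite{CLTT}.  Powers of $\ep$ do not exhaust the
possibilities.  An exactly solvable planar diffusion \cite{CGG} has an
exponent of order $1/\log(1/\ep)$, as do perturbations of balanced
random diagonal $2\times2$ matrices \cite{DH,GG,DSS,CGGH}.  Each of
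these results concerns a particular normal form.  General continuity
theorems \cite{AEV,LV}, on the other hand, bound the spread only from
above.  This leaves the following question: which scaling laws can
occur in general, and how does one tell which of them a given family
obeys?

In this paper, we show that there are only two kinds.  Unless
$\lambda_1=\bar\lambda$ for all small $\ep>0$, there are a constant
$c>0$ and a rational number $s$ such that
\begin{equation}\label{law}
\lambda_1-\bar\lambda\sim c\,\ep^s
\qquad\text{or}\qquad
\lambda_1-\bar\lambda\sim\frac{c\,\ep^s}{\log(1/\ep)}
\qquad(\ep\downarrow0).
\end{equation}
Apart from analyticity, we require only that the disorder have finite
moments.  The result comes with several complements.
\begin{enumerate}
\item The number $s$ is found by linear algebra.  After a reduction to
  irreducible families of determinant one, it is the order of
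  vanishing of the logarithm of the spectral radius of
  $\E(g\otimes\bar g)$.
\item The whole vector $(\lambda_k-\bar\lambda)_k$ has a non-zero
  limit on the scale \eqref{law}.
\item The law \eqref{law} holds for every linear stochastic
  differential equation whose coefficients are meromorphic in $\ep$.
  This includes small and large noise.
\item For \eqref{smallnoise}, if the mean square exponent is of order
  $\ep^s$ with $s<2$, then $\lambda_1\sim c\,\ep^s$ with $c>0$,
  whatever the matrices $B_i$ may be.  Every rational $s\in(0,2)$
  occurs.
\end{enumerate}
We study only the leading term of $\lambda_1-\bar\lambda$.  When that
difference has a positive limit, the next term can involve an
irrational power of $\ep$ \cite{DH,CGG}.

Our method is to regard $g$ as a single random matrix over a ring of
power series and to choose a lattice on which it is as nearly unitary
as possible.  The leading term on this lattice is a diffusion, defined
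up to the action of a compact group of fast rotations.  Some of the
ingredients are familiar elsewhere.  Lattices with non-degenerate
leading term are used to find the slope of a formal connection in
\cite{BrSa}.  Our averaging argument uses resolvent limits in the
manner of Kurtz \cite{Ku}, Hunt's description of invariant generators
\cite{Hu}, and Lindeberg's replacement method.  The choice of module
in Section~\ref{sec:power} is a form of Ribet's lemma \cite{Ri}.  The
optimization problem in Section~\ref{sec:log} extends the description
of the random field Ising chain by Brownian extrema \cite{FLM,CGH}.

The paper is arranged as follows.  The lattice is constructed in
Section~\ref{sec:lattices}.  In Section~\ref{sec:diffusions}, we prove
Theorem~\ref{limit}, which compares products of about $\ep^{-s}$
matrices with an effective diffusion.  Section~\ref{sec:primitive}
treats irreducible families.  By Theorem~\ref{primitive}, the first
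law in \eqref{law} holds when the effective diffusion has a positive
exponent, and the second holds otherwise.  The main results, for
arbitrary families and for stochastic differential equations, are
Theorems~\ref{main}, \ref{sde} and \ref{small} of
Section~\ref{sec:laws}.

\section{Adapted Lattices}\label{sec:lattices}

In this section, we define the families to be studied and attach a
lattice to each irreducible family.  The lattice will play the role
that diagonal rescaling plays for a single Jordan block.

\subsection{Weakly Random Families}

\begin{definition}
  A \emph{weakly random family} is a random holomorphic map $g$ from a
  fixed disc about $0$ to $\GL_d(\C)$ such that $g(0)$ is
  deterministic and $\sup(\|g\|+\|g^{-1}\|)$ has moments of all
  orders.  It is \emph{critical} if all eigenvalues of $g(0)$ have the
  same modulus.
\end{definition}

For example, $g_0\exp(\ep X)$ is weakly random if $X$ is bounded or
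Gaussian.  Let $g_1,g_2,\dots$ be independent copies of $g$, and set
$x_n=g_n\cdots g_1$.  Then $\lambda_1=\lim\frac1n\E\log\|x_n\|$, the
sum $\lambda_1+\dots+\lambda_k$ is the top exponent of
$\bigwedge^kg$, and $\bar\lambda=\frac1d\E\log|\det g|$.  The
\emph{mean square exponent} is
\[
\Lambda(\ep)=\lim\tfrac1n\log\E\|x_n\|^2 .
\]
It is the logarithm of the spectral radius of
$\cE=\E(g\otimes\bar g)$, so it is a convergent Puiseux series for
small $\ep>0$.  If $g$ is critical and $\det g=1$, then
$0\le2\lambda_1\le\Lambda$ and $\Lambda(0)=0$.  In that case, either
$\Lambda\equiv0$ or $\Lambda\sim\kappa\ep^s$ with $\kappa>0$ and $s>0$
rational.

Let $\cO=\C\{\ep\}$ be the ring of convergent power series, and let
$\cK$ be its field of fractions.  By \emph{ramification}, we mean the
replacement of the parameter $\ep$ by $\ep^{1/N}$.  This does not
affect the form of \eqref{law}, and it produces every finite extension
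of $\cK$.

\begin{definition}
  The family $g$ is \emph{irreducible} if no proper non-zero subspace
  of $\overline{\cK}^{\,d}$ is almost surely invariant under $g$.  It
  is \emph{primitive} if it is critical and irreducible, $\det g=1$,
  and the eigenvalues of $g(0)$ generate a torsion-free subgroup of
  $\C^\times$.
\end{definition}

Besides the theorem of Oseledets and standard stochastic calculus, we
use three classical facts.  In the first two, the matrices are
independent and identically distributed, and the logarithms of their
norms and of the norms of their inverses are integrable.
\begin{enumerate}[label=(F\arabic*)]
\item The top exponent of a product of block triangular matrices is
  the largest of the top exponents of the diagonal blocks \cite{FK}.
\item If the support generates a strongly irreducible subgroup of
  $\GL_m(\C)$ and all exponents are equal, then this subgroup has
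  relatively compact image in $\mathrm{PGL}_m(\C)$ (\cite{Fu},
  \cite[Chapter 4]{BQ}).
\item If two probability measures on a Euclidean space are at
  Prokhorov distance less than $\eta$, then they admit a coupling
  $(X,Y)$ with $\PP(|X-Y|>\eta)\le\eta$ \cite{St}.
\end{enumerate}

\subsubsection*{Conventions}
\begin{enumerate}
\item Estimates are for small real $\ep>0$, and $L=\log(1/\ep)$.
  Constants $C$ do not depend on $\ep$.
\item Complex conjugation acts on $\cK$ through the coefficients.
\item A \emph{random series} is $\ep^{-m}f$, where $f$ is a random
  holomorphic function on a fixed disc whose supremum has all moments.
\item We write $x=O_*(\ep^a)$ if $\|x\|\le X\ep^a$ for a random
  variable $X$ with all moments.
\end{enumerate}

\begin{lemma}\label{moments}
  If $x$ is a random series and $\E|x|=O(\ep^a)$, then $x=O_*(\ep^a)$.
\end{lemma}
\begin{proof}
  Let $x_b\ep^b$ be the first term of $x$ which is not almost surely
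  zero.  Cauchy's estimates give $x=x_b\ep^b+O_*(\ep^{b+1})$.  Hence
  $\E|x|\sim\ep^b\,\E|x_b|$, and $b\ge a$.
\end{proof}

\subsection{Construction of the Lattice}

Put $D=d^2$.  A lattice with a basis in the sum of $d$ copies of
$\cK^d$ determines a homomorphism $\rho:\Mat_d(\cK)\to\Mat_D(\cK)$ and
an $\cO$-algebra
\[
\fA=\rho(\Mat_d(\cK))\cap\Mat_D(\cO).
\]
This algebra is a direct summand of the $\cO$-module $\Mat_D(\cO)$.
An $\cO$-basis of $\fA$ therefore specializes, for each small
$\ep\ge0$, to a basis of a $D$-dimensional subalgebra
$\fA_\ep\subset\Mat_D(\C)$.  For $\ep>0$, we have
$\fA_\ep=\rho(\Mat_d(\C))$, but $\fA_0$ need not be semisimple.

\begin{theorem}\label{lattice}
  Let $g$ be primitive, and suppose that $\Lambda=O(\ep^s)$ with $s>0$
  rational.  After ramification, $s$ is an even integer and there is a
  homomorphism $\rho$ as above with the following properties.  Write
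  $g$ and $x_n$ for $\rho(g)$ and $\rho(x_n)$, and set
  $T=\lfloor\ep^{-s}\rfloor$.
  \begin{enumerate}
  \item $g^*g=1+O_*(\ep^{s/2})$ and $\E(g^*g)=1+O(\ep^s)$.  Moreover,
    $g=k_0+O_*(\ep)$, where $k_0$ is a deterministic unitary matrix
    with the same set of eigenvalues as the original matrix $g(0)$.
  \item For every $p$, $\E\max_{j\le n}\|x_j^{\pm1}\|^p\le
    C_pe^{C_pn/T}$.
  \item Every linear functional $\varphi$ on $\Mat_D(\C)$ satisfies
    \[
    \|\varphi|_{\fA_\ep}\|^2\le C\max_{n\le DT}\E|\varphi(x_n)|^2 .
    \]
  \end{enumerate}
\end{theorem}

\begin{proof}
  Choose $\kappa'>0$ with $\Lambda\le\kappa'\ep^s$, and put
  $\zeta=1-2\kappa'\ep^s$.  For a linear functional $\ell$ on $d\times
  d$ matrices, define
  \[
  q(\ell)^2=(1-\zeta)\sum_{n\ge0}\zeta^n\,\E|\ell(x_n)|^2 .
  \]
  The coefficients of this Hermitian form are entries of
  $(1-\zeta)(1-\zeta\cE)^{-1}$, so they lie in $\cK$.  Consider the
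  smallest subspace of $\Mat_d(\overline{\cK})$ that contains every
  $x_n$ almost surely.  By Fubini's theorem, it is an algebra, and by
  Burnside's theorem, it is all of $\Mat_d(\overline{\cK})$.  Thus $q$
  is positive definite over $\cK$.  After ramification, it has an
  orthonormal basis $\ell_1,\dots,\ell_D$.  The action
  $(x\cdot\ell)(u)=\ell(ux)$ on functionals is a sum of $d$ copies of
  the standard representation.  Let $\rho$ be its matrix in this
  basis.

  Shifting the index of summation gives $\E q(g\cdot\ell)^2\le
  \zeta^{-1}q(\ell)^2$.  In the notation of the theorem, this says
  that $\E(g^*g)\le\zeta^{-1}$.  The eigenvalues $\mu_i$ of $g^*g$
  have product one, so
  \[
  \Tr(g^*g)-D=\sum_i(\mu_i-1-\log\mu_i)\ge\sum_i(\sqrt{\mu_i}-1)^2 .
  \]
  It follows that $\E(g^*g)=1+O(\ep^s)$ and, by the Cauchy--Schwarz
  inequality, that $\E\|g^*g-1\|=O(\ep^{s/2})$.  Lemma~\ref{moments}
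  now gives $g=O_*(1)$ and $g^*g=1+O_*(\ep^{s/2})$.  In particular,
  the constant term of $g$ is unitary.  Traces may be computed in the
  original basis, so $\Tr(g_2^{-1}g_1)$ has constant term $D$.  A
  unitary matrix with this trace is the identity.  Hence the constant
  term $k_0$ is deterministic.  Its eigenvalues are found from the
  characteristic polynomial, and (1) is proved.

  For a unit vector $v$, write $|gv|^2=1+Y$.  By (1), $\E Y$ and
  $\E|Y|^j$, $j\ge2$, are $O(\ep^s)$.  Thus $\E|gv|^{2p}\le
  1+C_p\ep^s$ for integers $p\ge1$, and $\E|x_nv|^{2p}\le
  e^{C_pn/T}$.  Also, $(1-C\ep^s)^{-n}|x_nv|^2$ is a submartingale.
  Doob's inequality and $\det x_n=1$ give (2).

  To prove (3), we return to $d\times d$ matrices.  The number
  $a_n=\E|\ell(x_n)|^2$ is a linear function of $\cE^n$.  The $D\times
  D$ matrix $\cE^T$ has spectral radius at most $e^{\kappa'}$, so the
  Cayley--Hamilton theorem yields
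  \[
  a_{n+jT}\le C(j+1)^De^{\kappa'j}\max_{i<D}a_{n+iT}.
  \]
  Since $\zeta^T\to e^{-2\kappa'}$, we obtain $q(\ell)^2\le
  C\max_{n\le DT}a_n$.  Next, $q(\ell_i)=1$ implies that
  $\frac1T\sum_{n<T}\E|\ell_i(x_n)|^2\le C$.  Combining this with (2),
  we find for each $\ep$ a value $X$ of some $x_n$ such that
  $\sum_i|\ell_i(X)|^2+\|\rho(X)^{-1}\|\le C$.  Then, for any
  $x\in\Mat_d(\C)$,
  \[
  |\ell(x)|=|((X^{-1}x)\cdot\ell)(X)|\le C\,\|\rho(x)\|\,q(\ell).
  \]
  Taking $\ell=\varphi\circ\rho$ proves (3).
\end{proof}

\section{Effective Diffusions}\label{sec:diffusions}

In this section and the next, $g$ is primitive with
$\Lambda\sim\kappa\ep^s$, $\kappa>0$, and it is written as in
Theorem~\ref{lattice}.  Passing to $\rho(g)$ changes neither
$\lambda_1$ nor $\Lambda$.  The product $x_n$ may rotate on several
time scales shorter than $T$.  We will show that all of this motion
takes place in one compact group, and that what remains is a
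diffusion.

\subsection{The Scaling Limit}

\begin{theorem}\label{limit}
  There are a compact connected group $K\subset\mathrm U(D)$ and
  matrices $\hat A,\hat B_j$ such that the solution of
  \begin{equation}\label{effective}
  dh=\hat Ah\,dt+\sum_j\hat B_jh\circ dW_j,\qquad h_0=1,
  \end{equation}
  is invariant in law under conjugation by $K$ and has the following
  properties.
  \begin{enumerate}
  \item Fix $t_0>0$, and put $\theta=1/20$.  For small $\ep$ and
    $n\le t_0T$, one can couple $x_n$, $h$ and a random element $k\in
    K$ so that
    \[
    \PP\bigl(\|x_n-kh_{n/T}\|>\ep^\theta\bigr)\le\ep^\theta .
    \]
  \item There are random integers $\sigma\le2T$, independent of the
    $g_j$, with $\E\sigma\sim T/2$, such that $x_\sigma$ converges in
    law to $y=kh_\xi$.  Here $k$, $\xi$ and $h$ are independent, $k$
    is Haar distributed on $K$, and $\xi$ is uniform on $[0,1]$.
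  \item The algebra $\fA_0$ contains $K$, $\hat A$ and the $\hat B_j$.
    Each proper linear subspace of $\fA_0$ contains $y$ with
    probability zero.
  \item $\E\|h_t\|^2\ge e^{\kappa t}$ for all $t\ge0$.
  \end{enumerate}
\end{theorem}

We call $h$ the \emph{effective diffusion} of $g$.

\subsection{Slow Polynomials}

Let $\cP_m$ be the space of polynomials of degree at most $m$ in the
entries of $x\in\Mat_D(\C)$ and their conjugates.  Define
$\pi(g)f(x)=f(gx)$ and $M=\E\pi(g)$, so that $\E f(x_n)=M^nf(1)$.  We
call $f_\ep\in\cP_m\otimes\cO$ \emph{slow} if $(M-1)f_\ep=O(\ep^s)$.
Let $\cS_m\subset\cP_m$ be the space of constant terms of slow
elements, and let $\cS=\bigcup_m\cS_m$.

\begin{lemma}\label{slow}
  Products of slow elements are slow.  The algebra $\cS$ is stable
  under conjugation and right translation, it contains the entries of
  $x^*x$, and its elements satisfy $f(k_0x)=f(x)$.  There is an
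  operator $\cG$ on $\cS_m$, commuting with right translations, such
  that for $f\in\cS_m$, $n=\tau T\le T$ and $p\ge2$,
  \begin{align}
    \E f(x_n)&=f(1)+\tau\,\cG f(1)+O(\tau^2+\ep),\label{mean}\\
    \E\max_{j\le n}|f(x_j)-f(1)|^p&=O(\tau^{p/2}+\ep).\label{osc}
  \end{align}
  Finally, if $f\in\cP_m$ is arbitrary and $n=\lceil\ep^{1/2}T\rceil$,
  then $\frac1n\sum_{j<n}M^jf$ is within $O(\ep^{1/2})$ of $\cS_m$.
\end{lemma}

\begin{proof}
  Give $\cP_m$ the inner product for which the monomials
  $x^\alpha\bar x^\beta$ are orthogonal with squared norms
  $\alpha!\beta!$.  Then $\pi(g)^*=\pi(g^*)$, and
  $\pi(g)\pi(g)^*=\pi(g^*g)$.  By Theorem~\ref{lattice}(1), this
  operator is $1+O_*(\ep^{s/2})$ and its mean is $1+O(\ep^s)$.  Hence
  $\|M\|\le1+C\ep^s$.  If $f_\ep$ is slow, then
  \[
  \E|\pi(g)^*f_\ep-f_\ep|^2=
  \E|\pi(g)^*f_\ep|^2-2\re\langle f_\ep,Mf_\ep\rangle+|f_\ep|^2
  =O(\ep^s).
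  \]
  Using Lemma~\ref{moments} and applying $\pi(g)$, we get
  \begin{equation}\label{increment}
  \pi(g)f_\ep-f_\ep=O_*(\ep^{s/2}).
  \end{equation}
  The identity
  \[
  (M-1)(ff')=f(M-1)f'+f'(M-1)f+\E\bigl[(\pi(g)f-f)(\pi(g)f'-f')\bigr]
  \]
  now shows that products of slow elements are slow.  The other
  properties of $\cS$ hold because $M$ commutes with conjugation and
  right translation, $\E(g^*g)=1+O(\ep^s)$, and $M$ has constant term
  $\pi(k_0)$.

  Put $\cG_\ep=\ep^{-s}(M-1)$.  For a large constant $\omega$, we have
  $\re\langle(\omega-\cG_\ep)f,f\rangle\ge|f|^2$.  Thus
  $R_\ep=(\omega-\cG_\ep)^{-1}$ has norm at most one and satisfies
  $\re\langle R_\ep f,f\rangle\ge0$.  Its entries lie in $\cK$, hence
  in $\cO$, so $R_\ep=R_0+O(\ep)$.  The slow elements are exactly the
  elements of $R_\ep(\cP_m\otimes\cO)$.  Therefore $\cS_m$ is the
  image of $R_0$.  Since $\re\langle R_0f,f\rangle\ge0$ for all $f$,
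  the kernel of $R_0$ is orthogonal to its image, and $R_0$ is
  invertible on $\cS_m$.  Define $\cG=\omega-R_0^{-1}$ and
  $\iota=R_\ep R_0^{-1}$ on $\cS_m$.  Then
  \[
  \iota f=f+O(\ep),\qquad M\iota=\iota(1+\ep^s\cG)+O(\ep^{s+1}).
  \]
  Iterating the second relation gives \eqref{mean}.

  For \eqref{osc}, Theorem~\ref{lattice}(2) allows us to replace $f$
  by $f_\ep=\iota f$.  In the Doob decomposition of $f_\ep(x_j)$, the
  predictable increments are $O(\ep^s)$ in $L^p$.  The martingale
  increments are $O(\ep^{s/2})$ in $L^p$ by \eqref{increment}.
  Burkholder's inequality gives the estimate.

  Finally, let $a=\frac1n\sum_{j<n}M^jf$.  Since
  $(M-1)a=\frac1n(M^n-1)f$, the polynomial $a'=(\omega-\cG_\ep)a$ is
  $O(\ep^{-1/2})$.  Thus $a=R_\ep a'=R_0a'+O(\ep^{1/2})$.
\end{proof}

Let $K_0$ be the set of matrices $k$ with $f(k)=f(1)$ for all
$f\in\cS$.  By right invariance, these are the matrices with
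$f(kx)=f(x)$ for all $f\in\cS$ and all $x$.  They form a closed
subsemigroup of $\mathrm U(D)$, hence a compact group.  We define $K$
to be its identity component.  The eigenvalues of $k_0$ generate a
torsion-free group, so the closed group generated by $k_0$ is a torus.
Thus $k_0\in K$.

By the Hilbert basis theorem, we can fix $m\ge2$ such that $\cS_m$
already defines $K_0$.  Let $\Phi$ be a map whose coordinates are a
basis of the real elements of $\cS_m$ that vanish at $1$.  The map
$(1,\Phi)$ is equivariant for right translation.  Hence $\Phi$ has
constant rank on $\GL_D(\C)$ and induces an injective immersion of
$K_0\backslash\GL_D(\C)$.  Moreover, $\Phi$ is proper on $\Mat_D(\C)$,
because $x^*x$ is an affine function of $\Phi(x)$.  Let $\cN_\eta$ be
the $\eta$-neighborhood of $K$.

\begin{lemma}\label{local}
  For each small fixed $\eta>0$ and $n=\tau T\le T$, we have
  $\PP(x_n\notin\cN_\eta)=O(\tau^2+\ep)$.
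\end{lemma}
\begin{proof}
  Take $\eta<1$ such that the components of $K_0$ are more than
  $4\eta$ apart.  By \eqref{osc} with $p=4$, all $x_j$ with $j\le n$
  are within $\eta$ of $K_0$, outside an event of probability
  $O(\tau^2+\ep)$.  Since $g=k_0+O_*(\ep)$, all $g_j$ with $j\le T$
  are within $\eta$ of $k_0$, outside an event of probability
  $O(\ep)$.  Off these events, $x_j\in\cN_\eta$ implies
  $x_{j+1}\in\cN_{3\eta}$, and hence $x_{j+1}\in\cN_\eta$.
\end{proof}

\subsection{Proof of Theorem~\ref{limit}}

We begin by constructing $h$.  For a real function $u$ on
$\Mat_D(\C)$, let $\|u\|$ be the supremum of its derivatives of order
at most three.

\begin{lemma}\label{onestep}
  There is an equation \eqref{effective}, whose solution is invariant
  in law under conjugation by $K$, such that
  \[
  |\E u(x_n)-\E u(h_\tau)|\le C\|u\|(\tau^{3/2}+\ep)
  \]
  for $n=\tau T\le T$ and every left $K$-invariant function $u$.
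  Moreover, if $f$ is a real linear function of $\Phi$, then
  $\cG(f^2)(1)=\sum_j\bigl(df_1(\hat B_j)\bigr)^2$.
\end{lemma}
\begin{proof}
  Let $\cQ\subset\cS_{2m}$ be the space of real polynomials of degree
  at most two in $\Phi$.  Fix $\eta$ so small that $\Phi$ embeds a
  neighborhood of the closure of $K\backslash\cN_\eta$.  Then every
  $2$-jet at the base point of $K\backslash\GL_D(\C)$ is the jet of an
  element of $\cQ$.  If $f\in\cQ$ has the same $2$-jet as $u$, then
  \[
  |u-f|\le C(\|u\|+|f|)\bigl(|\Phi|^3+\mathbf 1_{\cN_\eta^c}\bigr).
  \]
  Lemmas~\ref{slow} and \ref{local} therefore give
  \begin{equation}\label{taylor}
  \E u(x_n)=u(1)+\tau\,\cG f(1)+O\bigl((\|u\|+|f|)(\tau^{3/2}+\ep)\bigr).
  \end{equation}
  Take $u=0$, and let first $\ep$ and then $\tau$ tend to zero.  We
  see that $f\mapsto\cG f(1)$ factors through a functional $\cD$ on
  $2$-jets.  By \eqref{mean}, $\cD$ is real, kills constants, and is
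  non-negative on squares of functions vanishing at the base point.
  It is invariant under right translation by $k\in K$, because $\cG
  f(k)=\cG f(1)$.

  Choose an $\Ad(K)$-invariant real complement $\mathfrak m$ to
  $\Lie(K)$ in $\Mat_D(\C)$.  In the chart $X\mapsto K\exp X$ on
  $\mathfrak m$, the group $K$ acts linearly by $\Ad$.  We may thus
  write $\cD=\partial_{\hat A}+\frac12\sum_j\partial_{\hat B_j}^2$,
  where $\hat A$ and $\sum_j\hat B_j\otimes_\R\hat B_j$ are
  $\Ad(K)$-invariant.  This gives the invariance of the law of $h$ and
  the formula for $\cG(f^2)(1)$.  By It\^o's formula, $\E
  u(h_\tau)=u(1)+\tau\cD u+O(\|u\|\tau^{3/2})$.  We conclude by
  choosing $f$ in \eqref{taylor} with $|f|\le C\|u\|$.
\end{proof}

Let $\cU$ be the unital algebra generated by $\hat A$ and the $\hat
B_j$.  Note that $h_t\in\cU$.

\begin{lemma}\label{subspace}
  A linear subspace $V\subset\Mat_D(\C)$ that contains $h_\xi$ with
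  positive probability contains $\cU$.
\end{lemma}
\begin{proof}
  We may assume that $V$ is minimal with this property.  If a real
  functional $\varphi$ kills $V$, the occupation times formula gives
  \[
  \int_0^1\mathbf 1_{\{\varphi(h_t)=0\}}\sum_j\varphi(\hat B_jh_t)^2\,dt=0 .
  \]
  Hence $\hat B_jh_\xi\in V$ almost surely on the event $h_\xi\in V$.
  By minimality, $\hat B_jV\subset V$.  Let $Y_t$ be the fundamental
  solution of $dY=\sum_j\hat B_jY\circ dW_j$ on $\Mat_D(\C)/V$.  The
  path $Y_t^{-1}(h_t\bmod V)$ is continuously differentiable, with
  derivative $Y_t^{-1}(\hat Ah_t\bmod V)$.  The derivative of such a
  path vanishes almost everywhere on its zero set.  Using minimality
  again, we get $\hat AV\subset V$.  Thus $V$ is a left $\cU$-module
  containing an invertible element of $\cU$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{limit}]
  Let $u$ be left $K$-invariant, and put $u_t(x)=\E u(h_tx)$.  By
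  conjugation invariance, $u_t$ is left $K$-invariant, and $\|u_t\|\le
  C\|u\|$ for $t\le t_0$.  Divide $[0,n]$ at points $n_i$ into
  $O(\ep^{-1/2})$ intervals of length at most
  $\lceil\ep^{1/2}T\rceil$.  Given $x_{n_i}$, apply
  Lemma~\ref{onestep} to the function $x\mapsto
  u_{(n-n_{i+1})/T}(x\,x_{n_i})$, whose norm is at most
  $C(1+\|x_{n_i}\|)^3\|u\|$.  This shows that consecutive terms of the
  sequence $\E u_{(n-n_i)/T}(x_{n_i})$ differ by $O(\ep^{3/4}\|u\|)$.
  Consequently,
  \[
  |\E u(x_n)-\E u(h_{n/T})|\le C\ep^{1/4}\|u\| .
  \]
  If $k$ is an independent Haar element of $K$, the same bound holds
  for $kx_n$ and $kh_{n/T}$ with an arbitrary test function.  We apply
  it to indicator functions mollified at scale $\ep^{1/16}$.  The two
  laws are then seen to be at Prokhorov distance $O(\ep^{1/16})$, and
  (F3) gives (1).

  Let $\sigma'$ be uniform on the integers in
  $[0,\lceil\ep^{1/2}T\rceil)$.  By Lemma~\ref{local}, every limit law
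  of $x_{\sigma'}$ is supported on $K$.  The last statement of
  Lemma~\ref{slow} shows that $\E f(x_{\sigma'}k)-\E f(x_{\sigma'})\to0$
  for all polynomials $f$ and all $k\in K$.  Thus $x_{\sigma'}$
  converges in law to Haar measure.  Put
  $\sigma=\lfloor\xi T\rfloor+\sigma'$.  Then $x_\sigma$ is
  $x_{\lfloor\xi T\rfloor}$ multiplied on the left by an independent
  copy of $x_{\sigma'}$.  In the limit, this factor absorbs the
  element $k$ of (1), and we obtain (2).

  Since $x_\sigma\in\fA_\ep$, we have $y\in\fA_0$ almost surely.  The
  support of $y$ contains $K$.  Hence $K\subset\fA_0$ and
  $h_\xi\in\fA_0$, so $\cU\subset\fA_0$ by Lemma~\ref{subspace}.
  Suppose that a linear functional $\varphi$ vanishes at $y$ with
  positive probability.  By the same lemma, $\varphi(k\,\cU)=0$ for a
  set of $k$ of positive Haar measure.  As $K$ is a connected real
  analytic manifold, this holds for all $k\in K$.  It follows from (1)
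  and Theorem~\ref{lattice}(2) that $\max_{n\le
  DT}\E|\varphi(x_n)|^2\to0$.  By Theorem~\ref{lattice}(3), $\varphi$
  vanishes on $\fA_0$.  This proves (3).

  Finally, $\E\|x_n\|^2\ge\|\E(x_n\otimes\bar x_n)\|\ge e^{n\Lambda}$.
  We get (4) by taking $n=\lfloor tT\rfloor$ and letting $\ep\to0$.
\end{proof}

\section{Primitive Families}\label{sec:primitive}

We now pass from time scale $T$ to infinite time.  Let $\hat\lambda$
be the top exponent of the effective diffusion.  Since $\det x_n=1$,
we have $|\det h_t|=1$, so $\hat\lambda\ge0$.

\begin{theorem}\label{primitive}
  Let $g$ be primitive, with $\Lambda\sim\kappa\ep^s$ and $\kappa>0$.
  \begin{enumerate}
  \item If $\hat\lambda>0$, then $\lambda_1\sim\hat\lambda\,\ep^s$.
  \item If $\hat\lambda=0$, then $\lambda_1\sim c\,\ep^s/L$ with
    $0<c<\infty$.  Here $c=\lim_{t\to\infty}\E F_t/t$, where $F_t$ is
    the Brownian functional defined in \eqref{lpp}.
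  \end{enumerate}
\end{theorem}

Both parts use the structure of $\fA_0$.  Let $\fJ$ be its radical,
and let $(\rho_a,V_a)$, $1\le a\le r$, be its simple modules.  Each
$V_a$ is a composition factor of the faithful module $\C^D$.  The
identity elements of the simple factors of $\fA_0/\fJ$ lift to
orthogonal idempotents $\bar e_a\in\fA_0$ with sum $1$.  These lift in
turn to orthogonal idempotents $e_a\in\fA$ with sum $1$, namely the
spectral projections of any lift of $\sum_aa\,\bar e_a$.

\subsection{Power Laws}\label{sec:power}

\begin{proof}[Proof of Theorem~\ref{primitive}(1)]
  By subadditivity, $T\lambda_1\le\frac1n\E\log\|x_{nT}\|$.  For fixed
  $n$, the right side tends to $\frac1n\E\log\|h_n\|$.  Thus $\limsup
  T\lambda_1\le\hat\lambda$.

  By (F1), $h$ has exponent $\hat\lambda$ on some $V_a$.  Consider the
  left $\fA$-module
  \[
  \fL=\Hom_\cO(e_a\fA,\cO),\qquad(xv)(u)=v(ux).
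  \]
  We identify its specializations $\fL_\ep$ with one Hermitian space
  by means of an $\cO$-basis.  For $\ep>0$, $\fL_\ep$ is a sum of
  copies of the standard representation, so $g$ has top exponent
  $\lambda_1$ on it.  If $0\ne v\in\fL_0$, then $v(e_au)\ne0$ for some
  $u$, so $e_auv\ne0$.  Hence $V_a$ is a composition factor of
  $\fA_0v$.

  Let $y_1,y_2,\dots$ be independent copies of $y$.  By conjugation
  invariance, $y_n\cdots y_1$ has the law of
  $kh_{\xi_1+\dots+\xi_n}$.  Its top exponent on $\fA_0v$ is therefore
  $\hat\lambda/2$.  The vectors of $\fA_0v$ which grow at a smaller
  rate under $y_n\cdots y_2$ form a proper subspace, independent of
  $y_1$.  By Theorem~\ref{limit}(3), $y_1v$ almost surely avoids this
  subspace.  We conclude that $\frac1n\E\log|y_n\cdots
  y_1v|\to\hat\lambda/2$ for every unit vector $v$.  The convergence
  is bounded in $v$, so
  \[
  \int\E\log|yv|\,d\nu(v)=\hat\lambda/2
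  \]
  for \emph{every} $y$-stationary probability measure $\nu$ on the
  projective space of $\fL_0$.

  Now let $\nu_\ep$ be a stationary measure for $x_\sigma$ on the
  projective space of $\fL_\ep$.  The top exponent of $x_\sigma$ is
  $\lambda_1\E\sigma$, so $\int\E\log|x_\sigma
  v|\,d\nu_\ep(v)\le\lambda_1\E\sigma$.  Every limit point of
  $\nu_\ep$ is $y$-stationary.  By Theorems~\ref{lattice}(2) and
  \ref{limit}(2), the integrals converge to $\hat\lambda/2$.  Since
  $\E\sigma\sim T/2$, we get $\liminf T\lambda_1\ge\hat\lambda$.
\end{proof}

\subsection{Logarithmic Laws}\label{sec:log}

Assume for the rest of the section that $\hat\lambda=0$, so that all
exponents of $h$ and of $y$ vanish.  Let $H$ be the closed group
generated by the support of $y$.  It is generated by $K$ and by the
paths of $h$, so it is connected.  It spans $\fA_0$, so it acts
strongly irreducibly on each $V_a$.  By (F2), there is a Hermitian
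norm on $V_a$ for which $e^{-\chi_a(z)}\rho_a(z)$ is unitary for all
$z\in H$, where $\chi_a(z)=\log|\det\rho_a(z)|/\dim V_a$.  The
homomorphisms $\chi_a$ vanish on $K$.

We fix a basis of $\C^D$ adapted to a composition series and to these
norms.  Using this basis changes matrix norms only by a bounded
factor.  The elements of $\fA_0$ are now block triangular.

Set $\psi_a(X)=\re\Tr\rho_a(X)/\dim V_a$ for $X\in\fA_0$.  The
exponent of $h$ on $V_a$ is $\psi_a(\hat A)$, which must be zero.
Liouville's formula thus gives
\begin{equation}\label{beta}
\beta_a(t):=\chi_a(h_t)=\sum_j\psi_a(\hat B_j)W_j(t).
\end{equation}

\begin{lemma}\label{nontrivial}
  The process $\beta=(\beta_a)$ is not identically zero.  Moreover,
  $\max_a\beta_a(t)\ge0$, and $\E\max_a\beta_a(t)=c_0\sqrt t$ with
  $c_0>0$.
\end{lemma}
\begin{proof}
  If $\beta=0$, then $h_n$ is a product of $n$ independent block
  triangular matrices with unitary diagonal blocks.  In that case,
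  $\E\|h_n\|^2$ grows polynomially, contrary to
  Theorem~\ref{limit}(4).  Since $|\det h_t|=1$, a combination of the
  $\beta_a$ with positive coefficients vanishes.  The other statements
  follow from this and Brownian scaling.
\end{proof}

A \emph{word} with $m$ switches is a sequence $w=(a_0,\dots,a_m)$ with
$a_i\ne a_{i-1}$.  Let $\val(w)$ be the least order of vanishing of an
element of
\[
e_{a_m}\fA\,e_{a_{m-1}}\fA\cdots\fA\,e_{a_0},
\]
with $\val(w)=0$ when $m=0$.  Then
\begin{equation}\label{cost}
\lfloor m/D\rfloor\le\val(w)\le C(m+1).
\end{equation}
Indeed, $\bar e_a\fA_0\bar e_b\subset\fJ$ for $a\ne b$, and
$\fJ^D=0$.  This gives the lower bound.  For the upper bound, note
that $\fA$ lies between $\ep^{C}\rho(\Mat_d(\cO))$ and
$\ep^{-C}\rho(\Mat_d(\cO))$, and that the order of $x\Mat_d(\cO)x'$ is
the sum of the orders of $x$ and $x'$.

For $|\eta|\le1/(2D)$, define
\begin{equation}\label{lpp}
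F_t^\eta(\beta)=\sup\Bigl\{\sum_{i=0}^m
\bigl(\beta_{a_i}(t_{i+1})-\beta_{a_i}(t_i)\bigr)-\val(w)+\eta m\Bigr\},
\qquad F_t=F_t^0(\beta).
\end{equation}
The supremum is over all words and all times $0=t_0\le\dots\le
t_{m+1}=t$.  Let $X$ be $t^{1/3}$ times the $\frac13$-H\"older
seminorm of $\beta$ on $[0,t]$.  The sum in \eqref{lpp} is at most
$X(m+1)^{2/3}$.  By \eqref{cost}, only words with $m\le C(1+X^3)$
matter, and
\begin{equation}\label{Fbound}
0\le\max_a\beta_a(t)\le F_t^\eta(\beta)\le C(1+X^3).
\end{equation}
In particular, $F_t^\eta$ has all moments and is continuous in $t$ and
$\eta$.

We will show that $F_t$ describes the logarithm of the norm of a
product of $tL^2T$ matrices, measured in units of $L$.  The following
estimate is used repeatedly.

\begin{lemma}\label{products}
  Let $u_1,\dots,u_n$ be block triangular.  Suppose that each $u_j$,
  and each product of consecutive diagonal parts, has norm at most
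  $R\ge1$.  Put $S=D(nR^2)^D$.  Then $\|u_n\cdots u_1\|\le S$.  If
  $\|u_j'-u_j\|\le\gamma$ and $nS\gamma\le1$, then
  \[
  \|u_n'\cdots u_1'-u_n\cdots u_1\|\le2nS^2\gamma .
  \]
\end{lemma}
\begin{proof}
  Split each $u_j$ into diagonal and strictly triangular parts.  A
  non-zero term of the expanded product has fewer than $D$ strictly
  triangular factors.  This bounds every product of consecutive $u_j$
  by $S$.  Expanding in the $u_j'-u_j$, we then bound the difference
  by $S((1+S\gamma)^n-1)$.
\end{proof}

Fix $t>0$, and let $G_j=g_{jT}\cdots g_{(j-1)T+1}$.  We apply
Theorem~\ref{limit}(1) independently to each $G_j$, obtaining
diffusions $h^{(j)}$ and elements $z_j=k_jh_1^{(j)}\in H$.  Concatenate
the paths $\chi_a(h^{(j)})$, and divide space by $L$ and time by
$L^2$.  The result is a process $b$ with the same law as $\beta$, and
\[
\chi_a(z_j)=L\bigl(b_a(j/L^2)-b_a((j-1)/L^2)\bigr).
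\]
Let $\Gamma$ be the event that $\|G_j-z_j\|\le C\ep^\theta$ and
$\|z_j^{\pm1}\|\le e^{\sqrt L}$ for all $j\le tL^2$.  Its complement
has probability $O(L^{-p})$ for every $p$.

\begin{lemma}\label{upper}
  If $n\le tL^2$ and $n/L^2\to t$, then for $p=1,2$,
  \[
  \limsup_{\ep\to0}\E\bigl(L^{-1}\log\|x_{nT}\|\bigr)^p\le\E F_t^p .
  \]
  In particular, $\limsup TL\lambda_1\le\E F_t/t$.
\end{lemma}
\begin{proof}
  Insert $1=\sum_ae_a$ before and after each factor of $G_n\cdots
  G_1$, and expand.  A term in which the index changes $m$ times
  determines a word $w$ and has the form
  \[
  P_mG_{j_m}P_{m-1}\cdots G_{j_1}P_0 .
  \]
  Here $P_i$ is a product of consecutive matrices $e_{a_i}G_je_{a_i}$,
  or is $e_{a_i}$ if that product is empty.  There are at most
  $r(rn)^m$ such terms.

  Work on $\Gamma$.  The diagonal blocks of $u_j=e^{-\chi_a(z_j)}\bar
  e_az_j\bar e_a$ are unitary or zero.  Apply Lemma~\ref{products}
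  with $u_j'=e^{-\chi_a(z_j)}e_aG_je_a$.  We obtain
  \[
  \|P_i\|\le\exp\Bigl(\sum_j\chi_{a_i}(z_j)+C\sqrt L\Bigr),
  \]
  where the sum is over the factors of $P_i$.  Next, expand each
  $P_i=e_{a_i}P_ie_{a_i}$ and each $G_{j_i}$ in a basis of $\fA$,
  keeping the idempotents in place.  Each resulting product of basis
  elements and idempotents is bounded by $C^{m+1}$ on a fixed disc and
  vanishes to order at least $\val(w)$.  By the Schwarz lemma and
  \eqref{cost}, our term has norm at most
  \[
  C^{m+1}\ep^{\val(w)}\prod_i\|P_i\|\prod_i\|G_{j_i}\|
  \le\exp\bigl(L(F^\eta_{n/L^2}(b)-\eta m)+C(m+1)\sqrt L\bigr).
  \]
  Fix a small $\eta>0$ and sum over all terms.  For small $\ep$, we
  get
  \[
  L^{-1}\log\|x_{nT}\|\le F^\eta_{n/L^2}(b)+\eta\qquad\text{on }\Gamma .
  \]
  The complement of $\Gamma$ contributes $o(1)$ to the moments,
  because $\log\|x_{nT}\|$ is non-negative and has fourth moment
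  $O(L^8)$.  Letting $\eta\to0$ proves the first statement.  The
  second follows from $nT\lambda_1\le\E\log\|x_{nT}\|$.
\end{proof}

\begin{lemma}\label{lower}
  There is a constant $C_1$, independent of $t$, such that
  \[
  \liminf_{\ep\to0}TL\lambda_1\ge(\E F_t-C_1)/t .
  \]
\end{lemma}
\begin{proof}
  First, we choose $C_1$.  For every $\Pi\in\fA_\ep$ and every unit
  vector $v\in\C^D$, there is $u\in\fA_\ep$ with
  \begin{equation}\label{align}
  \|u\|\le1,\qquad|\Pi uv|\ge\ep^{C_1}\|\Pi\| .
  \end{equation}
  To see this, conjugate $\rho$ over $\cK$ to $d$ copies of the
  standard representation.  This distorts norms by at most a fixed
  power of $\ep$.  Then take a rank one matrix sending the largest
  component of $v$ to a direction of maximal expansion for $\Pi$.

  Fix a large integer $J$ and a small $\delta>0$.  Put
  $n=J\lfloor tL^2/J\rfloor$, and write $G_n\cdots G_1=Q_J\cdots Q_1$,
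  where each $Q_i$ has $n/J$ factors.  Let $X_0,\dots,X_J$ be copies
  of $x_\sigma$, independent of each other and of everything else.
  Set
  \[
  Z=X_JQ_JX_{J-1}\cdots X_1Q_1X_0 .
  \]
  This matrix has the law of $x_N$, for an independent random integer
  $N=nT+O(T)$.  Multiplying independent copies of $Z$, we see that
  \begin{equation}\label{inf}
  \lambda_1\E N\ge\inf_{|v|=1}\E\log|Zv| .
  \end{equation}

  By Theorem~\ref{limit}(3) and induction, a non-zero multilinear map
  on $\fA_0^{J+1}$ is almost surely non-zero at independent copies of
  $y$.  The unit sphere in the space of multilinear maps to $\C^D$ is
  compact.  Conditioning on the $Q_i$ and using
  Theorem~\ref{limit}(2), we deduce that
  \begin{equation}\label{generic}
  |Zv|\ge L^{-1}\sup\bigl\{|u_JQ_J\cdots u_1Q_1u_0v|:
  u_i\in\fA_\ep,\ \|u_i\|\le1\bigr\}
  \end{equation}
  with probability $1-o(1)$, uniformly in $v$.

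  It remains to choose the $u_i$.  Let $\Omega$ be the event that each
  $b_a$ oscillates by at most $\delta$ on every subinterval of $[0,t]$
  of length $t/J$.  We work on $\Gamma\cap\Omega$.  Below, the
  constant in $\ep^{-C\delta}$ depends only on $D$, and $\delta$ is
  small in terms of $D$.  By Lemma~\ref{products}, $Q_i$ is within
  $\ep^{\theta/2}$ of the corresponding product $\tilde z_i$ of the
  $z_j$, and $\|\tilde z_i\|\le\ep^{-C\delta}$.

  Consider a run of consecutive indices $i$ and a fixed $a$.  Let $Y$
  be the ordered product of the $e_aQ_ie_a$ over this run, and let
  $\Delta$ be the corresponding increment of $b_a$.  Then
  \[
  Y':=e^{-L\Delta}Y+(1-e_a)=
  \prod_i\bigl(e^{-\chi_a(\tilde z_i)}e_aQ_ie_a+(1-e_a)\bigr).
  \]
  By Lemma~\ref{products} again, $Y'$ is within $\ep^{\theta/4}$ of a
  block triangular matrix of norm at most $\ep^{-C\delta}$ with
  unitary diagonal blocks.  The determinant of that matrix has modulus
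  one.  Hence $Y'$ is invertible in $\fA_\ep$, and after increasing
  $C$,
  \begin{equation}\label{run}
  \|Y'^{-1}\|\le\ep^{-C\delta},\qquad Y'^{-1}Y=e^{L\Delta}e_a .
  \end{equation}

  Now take a word $w=(a_0,\dots,a_m)$ and a division of
  $\{1,\dots,J\}$ into $m+1$ non-empty runs.  Define $Y_l'$ and
  $\Delta_l$ from the $l$th run and the letter $a_l$.  Choose
  $p_l\in e_{a_{l+1}}\fA e_{a_l}$ for $l<m$, and put $p_m=e_{a_m}$, so
  that $\Pi=p_m\cdots p_0$ vanishes to order exactly $\val(w)$.  Only
  finitely many words occur, so these choices can be fixed in advance.
  In the $l$th run, take $u_i=e_{a_l}$, except at its last index,
  where we take $u_i=p_lY_l'^{-1}e_{a_l}$.  Finally, take
  $u_0=e_{a_0}u$, with $u$ as in \eqref{align}.  By \eqref{run},
  \[
  u_JQ_J\cdots u_1Q_1u_0v=e^{L(\Delta_0+\dots+\Delta_m)}\,\Pi uv .
  \]
  Normalizing the $u_i$ costs a factor $\ep^{C\delta(m+1)}$ and a
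  constant depending on $J$.  Thus, on $\Gamma\cap\Omega$, the
  inequality \eqref{generic} implies
  \[
  L^{-1}\log|Zv|\ge\tilde F-C\delta-C_1-o(1).
  \]
  Here $\tilde F\ge0$ is defined like $F_{n/L^2}^{-C\delta}(b)$, with
  the times $t_i$ required to be distinct multiples of $n/(JL^2)$.

  On the remaining event, we use $\log|Zv|\ge-(D-1)\log\|Z\|$.  By
  Lemma~\ref{upper} and $N=nT+O(T)$, the second moment of
  $L^{-1}\log\|Z\|$ is at most $\E F_t^2+o(1)$.  Since $\E N\sim
  tL^2T$, \eqref{inf} gives
  \[
  t\liminf TL\lambda_1\ge\liminf\E(\tilde F\mathbf 1_\Omega)
  -C\delta-C_1-D\bigl(\E F_t^2\;\PP(\Omega^c)\bigr)^{1/2}.
  \]
  The law of $b$ does not depend on $\ep$.  As $J\to\infty$,
  continuity of $b$ shows that $\PP(\Omega^c)\to0$ and that the first
  term on the right tends to $\E F_t^{-C\delta}(\beta)$.  We finish by
  letting $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{primitive}(2)]
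  By Lemmas~\ref{upper} and \ref{lower}, all limit points of
  $TL\lambda_1$ lie in the interval $[(\E F_t-C_1)/t,\ \E F_t/t]$, for
  every $t>0$.  Thus $TL\lambda_1$ converges, and its limit is
  $c=\lim\E F_t/t<\infty$.  By \eqref{Fbound} and
  Lemma~\ref{nontrivial}, $\E F_t\ge c_0\sqrt t>C_1$ for large $t$.
  Hence $c>0$.
\end{proof}

\section{Scaling Laws}\label{sec:laws}

In this section, we remove the hypothesis of primitivity and apply the
result to stochastic differential equations.

\subsection{The Main Theorems}

\begin{theorem}\label{main}
  Let $g$ be a critical weakly random family.  Either
  $\lambda_1=\dots=\lambda_d$ for all small $\ep>0$, or there are a
  rational number $s>0$, an integer $j\in\{0,1\}$, and constants
  $c_1\ge\dots\ge c_d$ with $c_1>0$ such that
  \[
  \lambda_k(\ep)=\bar\lambda(\ep)+
  \bigl(c_k+o(1)\bigr)\frac{\ep^s}{(\log1/\ep)^j}
  \qquad(\ep\downarrow0,\ 1\le k\le d).
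  \]
\end{theorem}

Next, consider the equation
\begin{equation}\label{family}
dx=A(\ep)x\,dt+\sum_iB_i(\ep)x\circ dW_i
\end{equation}
in $\C^d$, driven by finitely many independent real Brownian motions.
Here $\bar\lambda=\frac1d\re\Tr A$.  The mean square exponent
$\Lambda$ is the largest real part of an eigenvalue of
\begin{equation}\label{generator}
\cL=A\otimes1+1\otimes\bar A+
\tfrac12\sum_i(B_i\otimes1+1\otimes\bar B_i)^2 .
\end{equation}

\begin{theorem}\label{sde}
  If $A$ and the $B_i$ are meromorphic at $0$, then the exponents of
  \eqref{family} satisfy the conclusion of Theorem~\ref{main}, with
  $s$ a rational number of arbitrary sign.  Suppose in addition that
  these matrices are traceless and have no common proper non-zero
  invariant subspace for small $\ep>0$.  Unless $\Lambda\equiv0$, one
  of $\lambda_1/\Lambda$ and $\lambda_1\log(1/\ep)/\Lambda$ then has a
  finite positive limit.
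\end{theorem}

For small noise, the logarithm cannot accompany a power smaller than
two.

\begin{theorem}\label{small}
  In \eqref{smallnoise}, let $A$ have purely imaginary spectrum and
  let the $B_i$ be arbitrary.  If $\Lambda\sim\kappa\ep^s$ with
  $\kappa>0$ and $s<2$, then $\lambda_1\sim c\,\ep^s$ with
  $0<c\le\kappa/2$.  In all other cases, $0\le\lambda_1=O(\ep^2)$.
\end{theorem}

\begin{rmk}
  Every rational $s\in(0,2)$ occurs in Theorem~\ref{small}.  Write
  $d=d_1+\dots+d_r$ with $r<d$, and consider the cyclic system
  $u_i^{(d_i)}=\ep\,u_{i-1}\dot W_i$, $i\in\mathbb Z/r$.  Here $A$ is
  nilpotent with Jordan blocks of sizes $d_i$, and each $B_i$ has rank
  one and square zero.  The matrix determinant lemma gives
  \[
  \det(\mu-\cL)=\mu^{d^2}\Bigl(1-\prod_{i=1}^r
  \binom{2d_i-2}{d_i-1}\frac{\ep^2}{\mu^{2d_i-1}}\Bigr).
  \]
  Hence $\lambda_1\sim c\,\ep^{2r/(2d-r)}$ with $c>0$.  The case
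  $r=1$, $d=2$ is the classical law $\ep^{2/3}$.
\end{rmk}

\begin{rmk}
  The logarithm does occur in Theorem~\ref{sde}, and hence, after a
  change of time, in Theorem~\ref{main}.  An example is the equation
  with $A=\ep\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$
  and $B_1=\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right)$,
  whose exponent is known exactly \cite{CGG}.
\end{rmk}

\subsection{Proofs}

\begin{proof}[Proof of Theorem~\ref{main}]
  Dividing $g$ by a holomorphic $d$th root of its determinant, we may
  assume that $\det g=1$ and $\bar\lambda=0$.  Replacing $g$ by a
  product of $m$ independent copies multiplies the exponents by $m$.
  We may therefore also assume that the eigenvalues of $g(0)$ generate
  a torsion-free group.  Choose logarithms of a basis of this group,
  and let $\Sigma$ be the exponential of their rational span.  These
  logarithms and $2\pi i$ are linearly independent over $\mathbb Q$,
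  so $\Sigma$ is divisible and torsion-free.

  Take a maximal flag of almost surely invariant subspaces of
  $\overline{\cK}^{\,d}$.  After ramification, it is defined over
  $\cK$.  Intersecting it with $\cO^d$, we get a deterministic change
  of basis in $\GL_d(\cO)$ that makes $g$ block triangular.  On a
  smaller disc, the diagonal blocks are irreducible critical weakly
  random families, say of sizes $d_i$.  Write the $i$th block as
  $\delta_ig^{(i)}$, where $\delta_i$ is a holomorphic $d_i$th root of
  its determinant with $\delta_i(0)\in\Sigma$.  Then $g^{(i)}$ is
  primitive.  The function $m_i=\E\log|\delta_i|$ is real analytic and
  vanishes at $0$.  By (F1),
  \[
  \lambda_1=\max_i\bigl(m_i+\lambda_1(g^{(i)})\bigr).
  \]

  By Theorem~\ref{primitive}, each of the functions $|m_i|$ and
  $\lambda_1(g^{(i)})$ either vanishes identically or is asymptotic to
  a positive multiple of some $\ep^sL^{-j}$ with $s>0$ and
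  $j\in\{0,1\}$.  If they all vanish, so does $\lambda_1$.  Otherwise,
  let $\phi$ be the largest scale that occurs.  Then $\lambda_1/\phi$
  converges.  Since $\sum_id_im_i=0$ and $\lambda_1(g^{(i)})\ge0$, we
  have $\max_i|m_i|\le d\max_im_i\le d\lambda_1$.  It follows that
  $\lambda_1(g^{(i)})\le(d+1)\lambda_1$.  Hence the limit of
  $\lambda_1/\phi$ is positive.

  Finally, we apply this result to $\bigwedge^kg$.  The sequence
  $S_k=\lambda_1+\dots+\lambda_k$ is concave, with $S_0=S_d=0$.  Thus
  $\lambda_1/d\le S_k\le d\lambda_1$ for $0<k<d$, and all of these
  sums have the same scale $\phi$.  Taking differences completes the
  proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sde}]
  Replacing $A$ and $B_i$ by $\ep^{2N}A$ and $\ep^NB_i$ multiplies
  $\Lambda$ and all exponents by $\ep^{2N}$.  We may therefore assume
  that the coefficients are holomorphic and vanish at $0$.  Let
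  $g(\ep)$ be the fundamental solution at time one.  Picard iteration
  shows that $g^{\pm1}$ is a holomorphic function with values in
  $L^p$, on a disc independent of $p$.  By Cauchy's estimates, $g$ has
  a version that is a weakly random family on a smaller disc.  Since
  $g(0)=1$, Theorem~\ref{main} applies.

  For the second statement, it suffices by Theorem~\ref{primitive} to
  check that $g$ is irreducible.  An invariant subspace over
  $\overline{\cK}$ specializes, for small $\ep>0$, to a subspace
  $V\subset\C^d$ which is almost surely invariant under $g(\ep)$.  Put
  $\tilde A=A+\frac12\sum_iB_i^2$.  Then $V$ is invariant under $\E
  g=e^{\tilde A}$, and $V\otimes\bar V$ is invariant under
  $\cE=e^{\cL}$.  As $\tilde A$ and $\cL$ are small, we may take
  logarithms.  Hence $V$ is invariant under $\tilde A$, and
  $V\otimes\bar V$ is invariant under $\sum_iB_i\otimes\bar B_i$.  If
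  $v\in V$ and $\varphi$ kills $V$, this gives
  $\sum_i|\varphi(B_iv)|^2=0$.  Thus $V$ is invariant under the $B_i$
  and under $A$, so it is trivial.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{small}]
  Since $0\le2\lambda_1\le\Lambda$, only the asymptotic formula needs
  proof.  First, suppose that the equation is traceless and
  irreducible.  Multiply $A$ by $\ep^2$ and the noise coefficients by
  $\ep$, and let $g$ be the resulting solution at time one.  It is
  primitive, with mean square exponent $\ep^2\Lambda$.  We use the
  constructions of the previous sections, but keep the original
  parameter $\ep$.  Thus $T\sim\ep^{-s-2}$ and $k_0=1$.  We must show
  that $\hat\lambda>0$.

  Let $\cL'$ be the generator of the diffusion $\rho(x_t)$, acting on
  polynomials of bounded degree.  Its eigenvalues tend to zero, and
  $M=e^{\cL'}\to1$.  Hence $\cL'=\log M=(1+o(1))(M-1)$.  Put
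  $\tilde B_i=\ep^{1-s/2}\rho(B_i)$, and write
  $(Xf)(x)=\frac{d}{du}f(e^{uX}x)|_{u=0}$.  The Leibniz rule gives
  \begin{equation}\label{carre}
  \ep^{-s-2}\bigl(\cL'(f_\ep^2)-2f_\ep\,\cL'f_\ep\bigr)
  =\sum_i(\tilde B_if_\ep)^2 .
  \end{equation}
  If $f_\ep$ is real and slow, the left side is bounded.  Taking for
  $f_\ep$ the real and imaginary parts of the entries of $x^*x$, we
  see that the Hermitian part of $\tilde B_i$ is bounded.  Since
  $s<2$, the eigenvalues of $\tilde B_i$ tend to zero.  But
  $\re\Tr\tilde B_i^2$ is the difference of the squared
  Hilbert--Schmidt norms of its Hermitian and anti-Hermitian parts.
  Therefore $\tilde B_i$ is bounded.  It thus lies in $\fA$, and its
  constant term $N_i\in\fA_0$ is nilpotent.

  Suppose that $\hat\lambda=0$.  Extend $\psi_a$ to a real linear
  functional on $\Mat_D(\C)$.  It kills $\Lie(K)$, so it equals $df_1$
  for some linear function $f$ of $\Phi$.  For $k\in K$, we have
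  $f(k)=0$ and $(N_if)(k)=\psi_a(k^{-1}N_ik)=0$.  Let $f_\ep$ be a
  real slow element with constant term $f$.  By \eqref{carre},
  $T(M-1)(f_\ep^2)$ converges to a polynomial $P$ that vanishes on
  $K$.  For $n=\lfloor\tau T\rfloor$, it follows that
  \[
  \E f(x_n)^2=\frac1T\sum_{j<n}\E P(x_j)+o(1)\qquad(\ep\to0).
  \]
  By Lemma~\ref{local} and Theorem~\ref{lattice}(2), the upper limit
  of the right side is $o(\tau)$ as $\tau\to0$.  Comparing with
  \eqref{mean}, we get $\cG(f^2)(1)=0$.  By Lemma~\ref{onestep},
  $\psi_a(\hat B_j)=0$ for all $j$.  This holds for every $a$, so
  $\beta=0$ by \eqref{beta}, contrary to Lemma~\ref{nontrivial}.

  In general, make $A$ and the $B_i$ simultaneously block triangular,
  with irreducible diagonal blocks.  On the $l$th block, the solution
  is a scalar process times the solution of a traceless equation of
  the same type, whose exponents we denote by $\lambda_1^{(l)}$ and
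  $\Lambda^{(l)}$.  The scalar has modulus $\exp(\ep\sum_ib_iW_i)$ for
  some real constants $b_i$.  Hence $\lambda_1=\max_l\lambda_1^{(l)}$.
  By the Cauchy--Schwarz inequality, $\Lambda$ is the largest mean
  square exponent of a diagonal block.  Theorem~\ref{lattice}(2),
  applied after the change of time above, shows that the fourth moment
  of the $l$th traceless solution grows at rate
  $O(\ep^2+\Lambda^{(l)})$.  A second use of the Cauchy--Schwarz
  inequality gives
  \[
  \Lambda\le C\bigl(\ep^2+\max_l\Lambda^{(l)}\bigr).
  \]
  Thus the least order $s'$ of the $\Lambda^{(l)}$ satisfies $s'\le
  s<2$.  By the irreducible case, $\lambda_1\sim c\,\ep^{s'}$ with
  $c>0$.  Finally, $2\lambda_1\le\Lambda$ forces $s'=s$ and
  $c\le\kappa/2$.
\end{proof}

\end{document}
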